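\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\disc}{disc}

\title{Lower bounds for counting \texorpdfstring{$A_5$}{A5}-quintic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Malle predicts that there are about $X^{1/2}\log X$ quintic fields with Galois group $A_5$ and discriminant at most $X$. We prove that there are at least $X^{1/3-\epsilon}$ for arbitrarily large $X$, and at least $X^{2/7-\epsilon}$ for all large $X$.
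\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Malle's conjecture \cite{Mal02,Mal04} describes how the number of fields with a given Galois group grows with the discriminant. For $A_4$, Loughran and Paterson \cite{LP} proved a lower bound of the predicted order, and the asymptotic count is the subject of a recent preprint of Xiao \cite{Xiao}. Their lower bound rests on the cubic resolvent and Kummer theory, which have no counterpart for a simple group. As they point out, for larger alternating groups the known bounds are far from the conjecture.

We treat the smallest non-abelian simple group. Let $N(X)$ be the number of isomorphism classes of $A_5$-quintic fields $K$ with $\Delta_K\leq X$. The conjectured order of $N(X)$ is $X^{1/2}\log X$. We show that its exponent of growth is at least two thirds of the conjectured one.

\begin{theorem}\label{thm:main}
Let $\epsilon>0$.
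\begin{enumerate}
\item There are arbitrarily large $X$ with $N(X)\geq X^{1/3-\epsilon}$.
\item For all sufficiently large $X$ we have $N(X)\geq X^{2/7-\epsilon}$.
\item If $N(X)\ll X^{2/3}$, then $N(X)\geq X^{1/3-\epsilon}$ for all sufficiently large $X$.
\end{enumerate}
\end{theorem}

The best published lower bound that we know of is $X^{59/960-\epsilon}$, with exponent about $0.061$, due to Pierce, Turnage-Butterbaugh and Wood \cite{PTW}. For $A_n$ with $n$ larger, Landesman, Lemke Oliver and Thorne \cite{LLOT} obtain exponents which approach $1/8$. Both papers specialise a family of polynomials at integer points; see also D\`ebes \cite{Deb}. In the other direction, Bhargava \cite[Thm.~1]{Bha10} proved that there are $O(X)$ quintic fields of absolute discriminant at most $X$. We do not reach Malle's exponent $1/2$, and we explain what is missing in \S\ref{sec:manin}.

Our fields come from principal quintics, meaning those with no terms in $x^4$ or $x^3$. We use the following ones.

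\begin{definition}\label{def:adm}
Let $M$ be a positive multiple of $30$, let $0<\epsilon<1$ and let $C\geq2$. A polynomial
\[f=Rx^5+5ax^2+15bx+3c,\qquad R,a,b,c\in\Z,\]
is \emph{admissible} if the following hold.
\begin{itemize}
\item[(A1)] $c$ is a prime not dividing $R$, we have $|R|\leq C^{6+\epsilon}$, and every complex root of $f$ has absolute value at most $1/C$.
\item[(A2)] $f$ has Galois group $A_5$.
\item[(A3)] $\ord_\ell R\leq\ord_\ell M$ for every prime $\ell\mid M$.
\item[(A4)] Let $\ell\nmid M$ be prime. If $\ell\mid R$ then $\ell\nmid a$. If $\ell\nmid R$ then $\ell$ is unramified in $\Q[x]/(f)$.
\end{itemize}
\end{definition}

We shall see that the field defined by $f$ has discriminant $O(R^2)$. The first step is to produce many admissible polynomials.

\begin{theorem}\label{thm:polys}
There is an $M$ such that, for every $0<\epsilon<1$ and all sufficiently large $C$, there are at least $C^{4-\epsilon}$ admissible polynomials.
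\end{theorem}

To prove this we attach a principal quintic of square discriminant to each point of a quadric threefold. Its leading coefficient is a quintic form $G$, which is singular along a curve. At points suitably close to this curve $c$-adically, $G$ is divisible by $c^4$, yet $c$ need not ramify. We find such points on the rational lines of the quadric, where the condition defines a lattice.

The second step is to show that these polynomials give many different fields. This would be easy if $R$ were usually cubefree. However, we use only one point on each line, which leaves no room for a cubefree sieve. Instead we bound the multiplicity of each field directly.

\begin{theorem}\label{thm:mult}
Fix $M$ and $\epsilon$, let $C$ be sufficiently large, and let $K$ be an $A_5$-quintic field. The number of admissible polynomials with a root in $K$ is
\[\ll C^{\epsilon}\bigl(1+C^{4/3}\Delta_K^{-2/9}\bigr),\]
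and it is zero unless $\Delta_K\ll C^{12+2\epsilon}$. The implied constants do not depend on $K$.
\end{theorem}

The root of an admissible polynomial is a very short isotropic vector for the trace form. We show that a hyperplane of the trace-zero space contains only $C^{o(1)}$ such roots, and then cover the roots by hyperplanes. Fields of small discriminant may still have large multiplicity. As in \cite{LLOT}, we control these by an upper bound for the number of fields, and this is the source of the exponent $2/7$.

\subsection{Relation to stacks and Manin's conjecture}\label{sec:manin}
This subsection is heuristic and is not used in the proofs. A family of $A_5$-quintics is a map from a variety to the stack $BA_5$, and Manin's conjecture for the variety suggests how many fields it supplies. A connected quintic cover of $\PP^1$ has branch divisor of degree at least $8$. The $B^2$ rational points of height at most $B$ therefore typically give discriminants of size at least $B^8$. So one expects no more than the exponent $1/4$ from a single cover of the line, such as those of Mestre \cite{Mes}.

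Our quadric has about $B^3$ points of height at most $B$, giving discriminants of size $B^{10}$. Imposing our congruence conditions for some $c$ of size $C$ should leave $B^3/C^2$ points, and lowers the discriminants to $(B^5/C^4)^2$. The choice $C=B$ would give Malle's exponent $1/2$. Theorem~\ref{thm:polys} corresponds to $C=B^{1/2}$. Beyond this range a typical line contains no suitable point.

\subsection{Overview of the paper}
In \S\ref{sec:family} we construct the family of quintics and describe the lines on the quadric. We prove Theorem~\ref{thm:polys} in \S\ref{sec:points}, and Theorems~\ref{thm:mult} and~\ref{thm:main} in \S\ref{sec:fields}.

\subsection{Notation and Conventions}
The letter $\ell$ denotes a prime, and $\ord_\ell$ is the valuation on $\overline{\Q}_\ell$ with $\ord_\ell \ell=1$. We write $\omega(n)$ for the number of prime factors of $n$, and $\zeta_3$ for a primitive cube root of unity. Implied constants may depend on $M$ and $\epsilon$.

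We use two standard facts about a Euclidean lattice of rank $2$, covolume $d$ and first minimum $\mu$. It has $O(1+r^2/d)$ primitive vectors of length at most $r$. Any translate of it has $\pi r^2/d+O(1+r/\mu)$ points in any disc of radius $r$.

\section{Principal quintics of square discriminant}\label{sec:family}

The link between principal quintics, the icosahedron and $\sqrt5$ goes back to Klein \cite{Kle}. We need an explicit integral version.

\subsection{A family over a quadric}
Let $\cO=\Z[\sqrt5]$, with conjugation $p\mapsto\bar p$ and norm $\cN$. Let $Q\subset\mathbb{A}^5_\Z$ be the cone of triples $v=(b,p,q)\in\Z\oplus\cO\oplus\cO$ with
\[\cN(p)-\cN(q)=20b^2.\]
On $Q$ put $\xi=p^2q^3$ and define the integral forms
\begin{align*}
m&=4b^2-\cN(q)=24b^2-\cN(p), & P&=384b^5-160b^3m+15bm^2,\\
G&=\xi+\bar\xi-P, & D&=(\xi-\bar\xi)/\sqrt5.
\end{align*}
Our family is
\[f_v(x)=Gx^5+5mx^2+15bx+3.\]
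Note that $f_{\lambda v}(x)=f_v(\lambda x)$. Over a field of characteristic not dividing $10$ with a chosen square root of $5$, we write $p_1,p_2$ for the images of $p,\bar p$, and similarly for other elements of $\cO$.

\begin{lemma}\label{lem:disc}
We have $\disc f_v=(3^25^3GD)^2$ and
\begin{equation}\label{eq:identity}
5D^2=G^2+2PG+4m^5-15b^2m^4.
\end{equation}
\end{lemma}
\begin{proof}
Expanding both sides shows that
\[P^2-4m^5+15b^2m^4=4(24b^2-m)^2(4b^2-m)^3.\]
The right side is $4\xi\bar\xi$. Since $5D^2=(G+P)^2-4\xi\bar\xi$, we obtain \eqref{eq:identity}. The discriminant of $Gx^5+a_2x^2+a_1x+a_0$ is $G^2$ times
\[108a_2^5a_0-27a_2^4a_1^2+G(2250a_2^2a_1a_0^2-1600a_2a_1^3a_0+256a_1^5)+3125G^2a_0^4.\]
For $(a_2,a_1,a_0)=(5m,15b,3)$ this expression is $3^45^5$ times the right side of \eqref{eq:identity}.
\end{proof}

The factor $D$ causes no ramification.

\begin{lemma}\label{lem:unram}
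If $v\in Q(\Z)$ and $\ell\nmid30G(v)$, then the splitting field of $f_v$ is unramified at $\ell$.
\end{lemma}
\begin{proof}
Let $U\subset Q_{\Z[1/30]}$ be the open subscheme where $G\neq0$. It is integral, and smooth over $\Z[1/30]$. Let $\widetilde U$ be its normalisation in the splitting field of the generic $f_v$. By Lemma~\ref{lem:disc} the Galois group lies in $A_5$.

Suppose that $f_v$ has at most three distinct roots at a geometric point of $U$. The Sylvester matrix of $f_v$ and $f_v'$ then has corank at least $2$. So the discriminant vanishes, as does its partial derivative with respect to the leading coefficient. This gives $D=G+P=0$, that is, $p_1q_1=p_2q_2=0$. These equations define a subset of codimension at least $2$ in every fibre of $U$.

Hence $f_v$ has at least four distinct roots at each point of codimension one. The inertia group there is contained in a group generated by a transposition. It also lies in $A_5$, so it is trivial. By purity of the branch locus \cite[Exp.~X, Thm.~3.1]{SGA1}, the finite map $\widetilde U\to U$ is \'etale. Pulling back along $v\in U(\Z_\ell)$ proves the lemma.
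\end{proof}

\begin{lemma}\label{lem:galois}
There are distinct primes $\ell_1,\ell_2>5$ and points $v_i\in Q(\F_{\ell_i})$, at which $G\,\cN(p)\cN(q)\neq0$, with the following property. If $v\in Q(\Z)$ reduces to a non-zero multiple of $v_i$ for $i=1,2$, then $f_v$ has Galois group $A_5$.
\end{lemma}
\begin{proof}
The polynomial $h=x^5+20x+16$ has Galois group $A_5$: its discriminant is $2^{16}5^6$, it is irreducible modulo $3$, and it has an irreducible cubic factor modulo $7$. By Chebotarev's theorem there are $\ell_1,\ell_2>5$ whose Frobenius elements are a $5$-cycle and a $3$-cycle.

Choose $p_0,q_0\in\cO/\ell_i$ of norms $24$ and $4$. Then $\zeta=96(3+\sqrt5)/(p_0^2q_0^3)$ has norm $1$. At $v_i=(1,p_0\zeta^{-1},q_0\zeta)$ we have $m=0$ and $G=192$, so $f_{v_i}(x)=\frac3{16}h(4x)$. The Galois group of $f_v$ is therefore a subgroup of $A_5$ of order divisible by $15$, hence all of $A_5$.
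\end{proof}

\subsection{Lines on the quadric}
We identify $Q$ with the cone over a Lagrangian Grassmannian. For $s,s'\in\cO$ put $[s,s']=(s\bar s'-\bar ss')/(2\sqrt5)$. On $W=\cO^2$, with elements $w=(s,t)$, take the unimodular alternating form $[s,s']+[t,t']$. Let $V\subset\bigwedge^2W$ be the kernel of this form. The basis $1,\sqrt5$ of $\cO$ gives Euclidean norms on $W$ and $V$. The formulae
\[b=[s,s'],\qquad p=s\bar t'-\bar ts',\qquad q=st'-ts'\]
for the coordinates of $(s,t)\wedge(s',t')$ define a linear map $V\to\Z\oplus\cO\oplus\cO$, which is an isomorphism after inverting $10$. The Pl\"ucker relation becomes $\cN(p)-\cN(q)=20b^2$. We may therefore regard decomposable elements of $V$ as points of $Q(\Z)$.

Over a field of characteristic not dividing $30$, projective points of $Q$ correspond to Lagrangian planes. Substituting the formulae above shows that if $b\neq0$, then the plane is
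\begin{equation}\label{eq:plane}
\{(s,t):2\sqrt5\,bt=q\bar s-\bar ps\}.
\end{equation}

For $w\neq0$ put $L_w=w\wedge w^\perp$, where $\perp$ refers to the alternating form. This is the line of $Q$ formed by the planes containing $w$. If $w\in W$ is primitive, then $L_w$ is a primitive sublattice of $V$ of rank $2$, and its formation commutes with reduction modulo any integer. Its covolume is $|w|^2$, because $w^\perp$ has covolume $|w|$.

\begin{lemma}\label{lem:lines}
\leavevmode
\begin{enumerate}
\item Over a field of characteristic not dividing $30$, if $s\neq0$ and $t\neq0$, then $m$ is not identically zero on $L_{(s,t)}$.
\item For $w$ in a non-empty Zariski open subset of $\PP^3_\Q$, the forms $G$ and $m$ have no common projective zero on $L_w$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), choose $s',t'$ with $[s,s']=1$ and $[t,t']=-1$. This shows that $b$ is not identically zero on the line. If $m$ were, then $p_1p_2=24b^2$ and $q_1q_2=4b^2$ would force all five coordinates to be proportional to $b$. This is impossible on a space of dimension $2$.

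For (2), we claim that the projective locus $G=m=0$ has dimension at most $1$. Its part with $b=0$ lies in the four lines $p_1p_2=q_1q_2=0$. Its part with $b=1$ lies in the irreducible surface $p_1p_2=24$, $q_1q_2=4$, on which $G=\xi_1+\xi_2-384$ is not constant. This proves the claim. Each point of $Q$ lies on a one-parameter family of lines, so the lines meeting this locus form a closed set of dimension at most $2$.
\end{proof}

\subsection{Choice of a base point}\label{sec:base}
The pairs $(w,v)$ with $v\in L_w$ form, projectively, a $\PP^1$-bundle over $\PP^3$, which satisfies weak approximation. We can therefore fix primitive vectors $w_0=(s_0,t_0)\in W$ and $v_0\in L_{w_0}$ such that $v_0$ satisfies the conditions of Lemma~\ref{lem:galois}, $w_0$ lies in the open set of Lemma~\ref{lem:lines}(2), and $s_0t_0\neq0$. Put
\[M=30\,\ell_1\ell_2\,G(v_0)^2.\]
If $v\in V$ is decomposable and $v\equiv v_0\bmod M$, then $f_v$ has Galois group $A_5$, and $\ord_\ell G(v)<\ord_\ell M$ for all $\ell\mid M$.

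By continuity there are $\rho>0$ and an open cone $\cC\subset W\otimes\R$ containing $w_0$ such that, for every $w=(s,t)\in\cC$:
\begin{itemize}
\item $s\neq0$ and $t\neq0$;
\item $G$ and $m$ have no common complex projective zero on $L_w$;
\item the real plane spanned by $L_w$ contains a disc $\cD_w$ of radius $\rho$ on which $|v|\asymp1$ and $|G(v)|\asymp1$, uniformly in $w$.
\end{itemize}

\section{Points near the singular curve}\label{sec:points}

We now prove Theorem~\ref{thm:polys}, with $M$ as in \S\ref{sec:base}. Throughout, $C$ is large and $c\in[C,2C]$ is a prime with $c\equiv1\bmod5$. We fix a square root of $5$ in $\F_c$.

\subsection{Preliminaries}
\subsubsection{The curve modulo $c$}
For $z\in\F_c^\times$ let $\gamma_z\in Q(\F_c)$ be the point
\[(b,p_1,p_2,q_1,q_2)=\bigl(1,\ 9z^3,\ \tfrac83z^{-3},\ \tfrac43z^{-2},\ 3z^2\bigr).\]
Here $\xi_1=\xi_2=192$ and $m=G=D=0$. By \eqref{eq:plane}, the corresponding plane $\Pi_z\subset W/cW$ has equations
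\begin{equation}\label{eq:Pi}
2\sqrt5\,t_1=\tfrac43z^{-2}s_2-\tfrac83z^{-3}s_1,\qquad 2\sqrt5\,t_2=9z^3s_2-3z^2s_1.
\end{equation}
We call a non-zero $w\in\Pi_z$ \emph{transverse} at $z$ if $\gamma_z$ is a simple zero of $D$ on $L_w$, and \emph{tangent} at $z$ otherwise. We use the same words for vectors of $W$ with such a reduction.

\begin{lemma}\label{lem:planes}
\leavevmode
\begin{enumerate}
\item The maps $(s,t)\mapsto s$ and $(s,t)\mapsto t$ are injective on $\Pi_z$. A non-zero vector lies in at most three of the planes $\Pi_z$.
\item The vectors tangent at $z$ lie in at most two one-dimensional subspaces of $\Pi_z$.
\item Let $1\leq A\leq c$. Among the $w\in W$ with $|w|\leq A$, there are $O(A^3)$ which reduce into some $\Pi_z$, and $O(A^2)$ which are tangent at some $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a basis of $\Pi_z$ we have $[s,s']=-[t,t']\neq0$, which gives the injectivity. For $s\neq0$, the second equation of \eqref{eq:Pi} has at most three solutions $z$. This proves (1).

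At $\gamma_z$, the differential of $D$ is non-zero and has no $db$ term, whereas the differential of the equation of $Q$ has such a term. Thus $dD$ is a non-zero linear form on the tangent space of $Q$ modulo $\gamma_z$. The lines of $Q$ through $\gamma_z$ form a smooth conic in the associated projective plane, and $dD$ vanishes at no more than two of its points. This proves (2).

The map $g_z(s_1,s_2,t_1,t_2)=(zs_1,s_2,z^{-2}t_1,z^3t_2)$ multiplies the alternating form by $z$, multiplies $D$ by $z^5$, and sends $\Pi_1$ to $\Pi_z$. It therefore sends the vectors tangent at $1$ to those tangent at $z$. So the two sets in (3) reduce into affine varieties of bounded degree, of dimensions at most $3$ and $2$ respectively. By the usual slicing argument, a variety of dimension $k$ and bounded degree has $O(A^k)$ points in a product of sets of size $O(A)$.
\end{proof}

\subsubsection{A lattice on each line}
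Let $w\in W$ be primitive and transverse at $z$. By Hensel's lemma, $L_w$ has a basis $e_1,e_2$ such that $e_1$ reduces to a multiple of $\gamma_z$ and $c^2\mid D(e_1)$. Put
\[L_{w,z}=\Z e_1+c^2\Z e_2.\]
This lattice has covolume $c^2|w|^2$. By uniqueness in Hensel's lemma, it contains every $v\in L_w$ which reduces to a non-zero multiple of $\gamma_z$ and has $c^2\mid D(v)$.

\begin{lemma}\label{lem:forms}
On $L_{w,z}$, the binary forms $a=m/c$ and $R=G/c^4$ have integer coefficients, and $R$ is not identically zero modulo $c$.
\end{lemma}
\begin{proof}
Let $v=e_1+c^2ye_2$ with $y\in\Z$. Then $c\mid m$, $c^2\mid D$ and $G+2P\equiv768b^5\not\equiv0\bmod c$. So \eqref{eq:identity} gives $c^4\mid G$. As $c>5$, interpolation at $y=0,\dots,5$ shows that the coefficients are integers. Dividing \eqref{eq:identity} by $c^4$ gives
\[5(D/c^2)^2\equiv2PR-15b^2a^4\bmod c.\]
Modulo $c$, the values of $P$, $b$ and $a$ do not depend on $y$. By transversality, $D/c^2$ is a non-constant linear function of $y$. Hence $R$ is not constant modulo $c$.
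\end{proof}

\subsection{Choosing the lines}

\begin{lemma}\label{lem:manyw}
There are $\gg c^3$ vectors $w=(s,t)\in W\cap\cC$ such that $c\leq|w|\ll c$, $w\equiv w_0\bmod M$, $w$ is transverse at some $z$, and no prime $\ell\nmid M$ divides $s$ or $t$. These vectors are primitive.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:planes}, the set $\Sigma\subset W/cW$ of vectors transverse at some $z$ has at least $(c-1)^3/3$ elements. Fix a half-open cube of side $1$ in $\cC$, parallel to the axes and at distance at least $1$ from the origin. Dilate it by $JMc$, where $J$ is a positive integer. The dilated cube has $J^4$ points in each class modulo $Mc$. So it has $J^4\#\Sigma$ points with $w\equiv w_0\bmod M$ and reduction in $\Sigma$.

By Lemma~\ref{lem:planes}(1), $c$ divides neither $s$ nor $t$ at these points. Removing those for which a prime $\ell\leq J$ with $\ell\nmid Mc$ divides $s$ or $t$ loses a proportion at most $8\sum_{\ell\geq7}\ell^{-2}<1/2$.

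Now let $\ell>J$. As $t\neq0$, there are $O(J^2c^2/\ell^2)$ possible $t$ divisible by $\ell$. For each, Lemma~\ref{lem:planes}(1) allows fewer than $c$ classes of $s$ modulo $c$, and so at most $J^2c$ values of $s$. The same holds with $s$ and $t$ exchanged. The primes $\ell>J$ therefore remove $O(J^3c^3)$ points, with implied constant independent of $J$. Taking $J$ to be a large constant gives the count. Primitivity follows from the last condition and the primitivity of $w_0$.
\end{proof}

The key point is that most of the lattices $L_{w,z}$ are not skew. A short vector of $L_{w,z}$ is a plane of small covolume, and we count such planes by their own shortest vectors.

\begin{lemma}\label{lem:skew}
Let $\eta>0$ be sufficiently small. Consider pairs $(w,z)$ with $w$ as in Lemma~\ref{lem:manyw} and transverse at $z$. The number of pairs for which $L_{w,z}$ has a non-zero vector of length at most $\eta c^2$ is $O(\eta^{1/3}c^3)$, uniformly in $\eta$.
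\end{lemma}
\begin{proof}
Write the short vector as $kv$, with $k\in\Z$ and $v=xe_1+ye_2$ primitive in $V$. We have $c^2\mid ky$ and $c^2\nmid k$. So $v$ reduces to a non-zero multiple of $\gamma_z$, and either $c^2\mid y$ or $c\mid k$. In particular
\begin{equation}\label{eq:cases}
c^2\mid D(v)\qquad\text{or}\qquad|v|\leq c.
\end{equation}

The primitive rank $2$ sublattice of $W$ corresponding to $v$ has covolume $|v|$, contains $w$, and reduces to $\Pi_z$. Let $w',w''$ be a reduced basis of it, and let $A\leq B$ be the powers of $2$ with $A\leq|w'|<2A$ and $B\leq|w''|<2B$. Then $AB\asymp|v|$, so $A\ll\eta^{1/2}c$. For small $\eta$ the primitive vector $w$ is longer than $w'$, and hence independent of it. Thus $B\ll c$, and a given $v$ comes from $O(c^2/(AB))$ pairs $(w,z)$.

We claim that there are $O(A^2B)$ possible $v$ for given $A$ and $B$. Once $w'$ is chosen, there are at most three choices of $z$. Then $v$ is a primitive vector of length $O(AB)$ in the index $c$ sublattice of $L_{w'}$ determined by $\gamma_z$. That sublattice has covolume $\asymp A^2c$, which leaves $O(1+B^2/c)$ choices of $v$. We apply Lemma~\ref{lem:planes}(3) in three cases, which by \eqref{eq:cases} are exhaustive.
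\begin{itemize}
\item If $w'$ is tangent at $z$, there are $O(A^2)$ choices of $w'$, and $1+B^2/c\ll B$.
\item If $|v|\leq c$, there are $O(A^3)$ choices of $w'$, and $1+B^2/c\ll B/A$.
\item If $w'$ is transverse at $z$ and $c^2\mid D(v)$, there are $O(A^3)$ choices of $w'$. Now $v\in L_{w',z}$, which leaves only $O(1+B^2/c^2)=O(1)$ choices of $v$.
\end{itemize}
This proves the claim, so each $(A,B)$ contributes $O(Ac^2)$ pairs. Summing over powers of $2$ gives
\[\ll c^2\sum_{A\ll\eta^{1/2}c}A\log(2c/A)\ll\eta^{1/3}c^3.\qedhere\]
\end{proof}

Fix $\eta$ small enough. Lemmas~\ref{lem:manyw} and~\ref{lem:skew} then leave $\gg c^3$ pairs $(w,z)$ for which $L_{w,z}$ has first minimum $\gg c^2$. We call these pairs \emph{good}. As the covolume is $\asymp c^4$, the lattice of a good pair has a basis of vectors of length $\asymp c^2$.

\subsection{Choosing a point on each line}
Put $Y=C^{2+\epsilon/6}$.

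\begin{lemma}\label{lem:sieve}
For each good pair $(w,z)$ there is a $v\in L_{w,z}\cap Y\cD_w$ such that $v\equiv v_0\bmod M$, $c\nmid b(v)R(v)$, and no prime $\ell\nmid M$ divides both $R(v)$ and $a(v)$.
\end{lemma}
\begin{proof}
Write $L=L_{w,z}$. Since $w\equiv w_0\bmod M$ and $c\nmid M$, the condition $v\equiv v_0\bmod M$ defines a coset of $ML$ in $L$. In a reduced basis of $L$, the forms $R$ and $a$ have coefficients of size $C^{O(1)}$. Their resultant $r$ is non-zero, because $w\in\cC$. Let $S$ be the set of primes $\ell\nmid M$ dividing $cr$, so that $\#S\ll\log C/\log\log C$.

A prime $\ell\nmid Mcr$ divides both $R(v)$ and $a(v)$ only if $v\in\ell L$. For $\ell\in S$, the vectors to be avoided lie in a union of sublattices $L_1,\dots,L_k$ of index $\ell$, with $1\leq k\leq6$. For $\ell=c$ this follows from Lemma~\ref{lem:forms} and $c\nmid b(e_1)$. For $\ell\neq c$ it holds because $a$ is non-zero modulo $\ell$, by Lemma~\ref{lem:lines}(1). The complement of this union has density at least $1-6/\ell$, and indicator function
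\[1-\mathbf{1}_{L_1}-\dots-\mathbf{1}_{L_k}+(k-1)\mathbf{1}_{\ell L}.\]

Let $T=Y/c^2\asymp C^{\epsilon/6}$. We multiply these indicator functions over $\ell\in S$, and exclude $\ell L$ for $\ell\nmid Mcr$ by M\"obius inversion over $d$ coprime to $Mcr$. Only $d\ll T$ can occur, as $0\notin Y\cD_w$. Each resulting term counts a coset of a sublattice of $dL$ in a disc of radius $\rho Y$, with error $O(T/d)$. Completing the sum over $d$ in the main term costs $O(T)$. Hence the number of suitable $v$ is a main term $\gg7^{-\#S}T^2$ plus an error $O(O(1)^{\#S}T\log T)$. This is positive for large $C$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:polys}}
For each good pair take $v$ as in Lemma~\ref{lem:sieve}, and put
\[f(x)=c\,f_v(x/c)=Rx^5+5ax^2+15bx+3c.\]
We check that $f$ is admissible. We have $|v|\asymp Y$ and $|G(v)|\asymp Y^5$, so the roots of $f_v$ are $O(1/Y)$. Therefore $R\ll C^{6+5\epsilon/6}$ and the roots of $f$ are $O(C^{-1-\epsilon/6})$. This gives (A1). Conditions (A2) and (A3) follow from \S\ref{sec:base}.

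Lemmas~\ref{lem:unram} and~\ref{lem:sieve} give (A4) for $\ell\neq c$. Modulo $c$ we have $f\equiv x(Rx^4+5ax+15b)$ with $Rb\neq0$. A repeated root $x_0$ is non-zero and satisfies $ax_0+4b=0$, so there is at most one. It is not a triple root, since $12Rx_0^2\neq0$. The inertia group at $c$ is thus contained both in $A_5$ and in a group generated by a transposition. It is therefore trivial, which completes (A4).

It remains to count. Each $v$ is primitive in $V$ and has $|v|\geq c^2$. Its plane therefore contains $O(1)$ primitive vectors of length $O(c)$, so $v$ comes from $O(1)$ good pairs. Summing over $c$ gives $\gg C^4/\log C$ distinct pairs $(c,v)$. The polynomial $f$ determines $c$, $b$ and $m$, and hence $\cN(p)$ and $\cN(q)$. These norms are non-zero, as they are non-zero modulo $\ell_1$. By the divisor bound and the unit theorem, only $C^{o(1)}$ elements of $\cO$ of size $O(Y)$ have a given non-zero norm. So we obtain $C^{4-o(1)}$ distinct polynomials. \qed

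\section{Counting \texorpdfstring{$A_5$}{A5}-quintics}\label{sec:fields}

We now pass from polynomials to fields. Let $K$ be an $A_5$-quintic field, let $K^0$ be its trace-zero subspace, and let $\cA\subset K$ be the set of roots of admissible polynomials. An element $\alpha\in\cA$ has norm $-3c/R$, so by (A1) it determines its polynomial. It satisfies $\Tr\alpha=\Tr\alpha^2=0$. Moreover $R\alpha$ is an algebraic integer, so by (A3) $M\alpha$ is integral at the primes dividing $M$.

\subsection{Polynomials to isotropic vectors}
Given an ordering $\beta\mapsto\beta_1,\dots,\beta_5$ of the embeddings $K\to\overline{\Q}_\ell$, put
\[\beta_0=\beta_1+\beta_2+\beta_3,\qquad\beta_\pm=\beta_1+\zeta_3^{\pm1}\beta_2+\zeta_3^{\mp1}\beta_3.\]
Then
\begin{equation}\label{eq:trace}
\Tr(\beta\beta')=\tfrac13(\beta_0\beta_0'+\beta_+\beta_-'+\beta_-\beta_+')+\beta_4\beta_4'+\beta_5\beta_5'.
\end{equation}

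\begin{lemma}\label{lem:local}
Let $\alpha\in\cA$, let $\ell\nmid M$ divide $R$, and put $e=\frac13\ord_\ell R$. For some ordering of the embeddings, $\alpha_0,\alpha_4,\alpha_5$ are integral, $\ord_\ell\alpha_-=-e$ and $\ord_\ell\alpha_+\geq e$. Moreover $\ord_\ell\Delta_K\leq2$, and $e\in\Z$ if $\ell\nmid\Delta_K$.
\end{lemma}
\begin{proof}
Since $\ell\nmid5a$, the Newton polygon gives three roots $\alpha_1,\alpha_2,\alpha_3$ of valuation $-e$ and two integral roots. As $\Tr\alpha=0$, the sum $\alpha_0$ is integral. So the smaller of the valuations of $\alpha_\pm$ is $-e$. After swapping $\alpha_2$ and $\alpha_3$ if necessary, it is attained by $\alpha_-$. As $\Tr\alpha^2=0$, \eqref{eq:trace} shows that $\alpha_+\alpha_-$ is integral, which gives the bound for $\alpha_+$.

The inertia group is tame, and is generated by an element of $A_5$ preserving $\{1,2,3\}$. This element is not a $5$-cycle, so $\ord_\ell\Delta_K\leq2$. If $\ell$ is unramified, then the valuation $-e$ is an integer.
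\end{proof}

For each $\alpha\in\cA$ and each such $\ell$, we fix one such ordering. We also put $y=\prod_{\ell\nmid M\Delta_K}\ell^{(\ord_\ell R)/3}$, which is an integer. Every ramified prime $\ell\nmid M$ divides $R$, and the primes dividing $M$ contribute $O(1)$ to $\Delta_K$. Hence
\begin{equation}\label{eq:y}
\Delta_K^{1/2}y^3\ll|R|\leq C^{6+\epsilon}.
\end{equation}

\begin{lemma}\label{lem:gap}
For large $C$, at most $120^{\omega(R)}$ elements of $\cA$ have a given value of $R$.
\end{lemma}
\begin{proof}
Suppose that $\alpha,\alpha'\in\cA$ have the same $R$, and the same ordering at each $\ell\mid R$ with $\ell\nmid M$. By Lemma~\ref{lem:local} and \eqref{eq:trace}, $M^2\Tr(\alpha\alpha')$ is an integer. Its absolute value is at most $5M^2/C^2$, so it is zero. Thus $\alpha$ and $\alpha'$ span a totally isotropic subspace of $K^0$.

As $\Delta_K$ is a square, the trace form on $K^0$ has determinant $5$ modulo squares. A non-degenerate quaternary form with a totally isotropic plane has square determinant. Therefore $\alpha'=\lambda\alpha$ with $\lambda\in\Q$. Taking norms gives $c'=\lambda^5c$. Since $c$ and $c'$ are primes, $\lambda=1$.
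\end{proof}

\subsection{Hyperplanes}
The primes dividing $R$ impose a condition of codimension $2$ on $\alpha$. As in Ekedahl's sieve \cite{Eke}, on a curve such a condition forces them to divide a fixed resultant.

\begin{lemma}\label{lem:hyperplane}
A proper subspace of $K^0$ contains at most $C^{o(1)}$ elements of $\cA$, uniformly in $K$ and the subspace.
\end{lemma}
\begin{proof}
Let $\cA'$ be the set of these elements, which we assume is non-empty. We first find a non-zero algebraic integer $\beta\in K^0$, orthogonal to $\cA'$, whose conjugates have size $C^{O(1)}$. Fix $\alpha\in\cA'$ and look for $\beta=\sum_{j=0}^4n_j(R\alpha)^j$. The span of $\cA'$ has a basis of at most three elements of $\cA'$. So the conditions on $\beta$ are at most four homogeneous linear equations in the five integers $n_j$, with integer coefficients of size $C^{O(1)}$. Cramer's rule gives a suitable solution.

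Consider
\[\nu=\prod_{i,j,k\text{ distinct}}(\beta_i+\zeta_3\beta_j+\zeta_3^2\beta_k),\]
where the indices run from $1$ to $5$. This is a rational integer of size $C^{O(1)}$. We claim that $\nu\neq0$. The Galois closure of $K$ is linearly disjoint from $\Q(\zeta_3)$, and $A_5$ is $3$-transitive. So if one factor vanished, then all would. Comparing the factors $(1,2,3)$ and $(4,2,3)$ would give $\beta_1=\beta_4$. As $K$ has prime degree, $\beta$ would be rational, hence zero. This proves the claim.

Now let $\alpha$ be any element of $\cA'$, and let $\ell\nmid M$ divide its coefficient $R$. Since $\Tr(\alpha\beta)=0$, Lemma~\ref{lem:local} and \eqref{eq:trace} show that $\alpha_-\beta_+$ is integral. Thus $\ord_\ell\beta_+\geq e$. Three of the factors of $\nu$ are unit multiples of $\beta_+$, so $\ord_\ell\nu\geq3e=\ord_\ell R$. With (A3) this gives $R\mid M\nu$. The divisor bound and Lemma~\ref{lem:gap} complete the proof.
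\end{proof}

The next lemma is a case of a result of B\'ar\'any, Harcos, Pach and Tardos \cite{BHPT}. We include the short proof.

\begin{lemma}\label{lem:cover}
Let $\Lambda$ be a Euclidean lattice of rank $4$ and covolume at least $1$. Its vectors of length at most $H$ lie in a union of $O(1+H^{4/3})$ proper subspaces of $\Lambda\otimes\Q$.
\end{lemma}
\begin{proof}
We may assume that these vectors span. By Minkowski's second theorem, in a reduced basis their coordinates satisfy $|x_i|\leq X_i$, where $X_i\geq1$ and $\prod X_i\ll H^4$. Put $\phi(T)=\prod(1+\lfloor T/X_i\rfloor)$, and let $T$ be the least positive integer with $\phi(T)>8T+1$. Since $\phi(T)\geq T^4/\prod X_i$, we have $T\ll H^{4/3}$. By minimality, $\phi(T)\leq16\phi(T-1)\ll T$.

For a given $x$, the $\phi(T)$ sums $\sum n_ix_i$ with integers $0\leq n_i\leq T/X_i$ lie in $[-4T,4T]$, so two of them agree. Hence $x$ lies in a hyperplane $\sum n_ix_i=0$ with $|n_i|\leq T/X_i$. There are at most $16\phi(T)$ such hyperplanes.
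\end{proof}

\subsection{Proof of Theorem \ref{thm:mult}}
We may assume that $\cA$ is non-empty. Then \eqref{eq:y} gives $\Delta_K\ll C^{12+2\epsilon}$.

To $\alpha\in\cA$ we attach the lattice $\Lambda$ of those $\beta\in K^0$ which satisfy the following local conditions. At each $\ell\mid\Delta_K$ with $\ell\nmid M$, using the ordering and the number $e$ belonging to $\alpha$, we require
\[\beta_0,\beta_4,\beta_5\text{ integral},\qquad\ord_\ell\beta_+\geq e,\qquad\ord_\ell\beta_-\geq-e.\]
At every other prime we require $\beta$ to be integral.

By \eqref{eq:trace}, the trace form is integer-valued on $\Lambda$, and it is non-degenerate. Give $K^0$ the Euclidean norm coming from the five complex embeddings. The square of the covolume of $\Lambda$ is then the absolute determinant of the trace form, so it is at least $1$. By Lemma~\ref{lem:local} we have $My\alpha\in\Lambda$. By (A1) and \eqref{eq:y}, this vector has length
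\[\ll y/C\ll C^{1+\epsilon/3}\Delta_K^{-1/6}.\]
Lemmas~\ref{lem:hyperplane} and~\ref{lem:cover} therefore show that a given $\Lambda$ comes from at most
\[C^{o(1)}\bigl(1+C^{4/3+4\epsilon/9}\Delta_K^{-2/9}\bigr)\]
elements of $\cA$.

Finally, $\Lambda$ is determined by at most $\omega(\Delta_K)$ orderings and by the part of $R$ supported on the primes dividing $\Delta_K$. By Rankin's trick, the number of possibilities for this part is at most $C^{7\delta}\prod_{\ell\mid\Delta_K}(1-\ell^{-\delta})^{-1}$, for any $\delta>0$. Since $\omega(\Delta_K)\ll\log C/\log\log C$, there are only $C^{o(1)}$ lattices $\Lambda$. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Let $X$ be large, let $0<\epsilon<1$, and put $C=X^{1/(12+3\epsilon)}$. By Theorem~\ref{thm:mult}, every admissible polynomial defines a field of discriminant at most $X$. We sum the bound of that theorem over $K$ and compare with Theorem~\ref{thm:polys}. As $\epsilon$ is arbitrary, we find that
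\begin{equation}\label{eq:final}
N(X)+X^{1/9}\sum_{\Delta_K\leq X}\Delta_K^{-2/9}\geq X^{1/3-o(1)},
\end{equation}
where the sum runs over $A_5$-quintic fields.

Suppose that $N(X)\ll X^\theta$ for some $\theta\geq2/3$. When the fields are listed by discriminant, the $j$th has discriminant $\gg j^{1/\theta}$. So the sum in \eqref{eq:final} is $O(N(X)^{1-2/(9\theta)})$. It follows that
\begin{equation}\label{eq:theta}
N(X)\geq X^{2\theta/(9\theta-2)-o(1)},
\end{equation}
since $2\theta/(9\theta-2)\leq1/3$.

Bhargava's theorem allows $\theta=1$, and then \eqref{eq:theta} gives (2). Taking $\theta=2/3$ gives (3). If (1) failed for some $\epsilon$, then the hypothesis of (3) would hold, and its conclusion would be a contradiction. \qed

\end{document}
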